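# Stationary spacetimes are boundary rigid among time-dependent metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Uhlmann, Yang and Zhou proved boundary rigidity from the time separation function for pairs of stationary metrics near the Minkowski metric, under three further a priori conditions. We remove these conditions and allow one of the two metrics to depend arbitrarily on time. The Minkowski metric may be replaced by $-dt^2+h$, where $h$ is any simple metric with s-injective ray transform. We also prove Hölder stability with every exponent below $1/2$, and show that the exponent $1/2$ fails. The linearized problem has no Hölder stability, and the proof rests on a positivity property of the second variation.

## 1. Introduction

Let $(M,h)$ be a compact Riemannian manifold of dimension $n\ge2$ with the following two properties.

- It is *simple*: the boundary is strictly convex and all exponential maps are diffeomorphisms onto $M$.
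- It is *s-injective*: a symmetric 2-tensor with zero integral over all maximal geodesics is the symmetrized derivative of a 1-form vanishing on $\partial M$.

Among simple metrics, s-injectivity holds in dimension two [PSU], in nonpositive curvature [Sh], and on an open dense set [SU]. It is an open condition [SU]. The corresponding statements for functions and 1-forms hold on every simple manifold (Mukhometov, Anikonov–Romanov; see [PSU]). Strictly convex Euclidean domains are examples.

Put $g_0=-dt^2+h$ on $\mathbb R\times M$. All metrics are smooth, and $C^k$ norms are supremum norms over the whole cylinder. A metric is *stationary* if it is independent of $t$. The time separation $\tau_g(z,w)$ is the supremum of the lengths of future causal curves from $z$ to $w$, or $0$ if there are none. Set
$$\delta_T(g,\tilde g)=\sup\{|\tau_g-\tau_{\tilde g}|(z,w):\ z,w\in\mathbb R\times\partial M,\ |t_z-t_w|\le T\}.$$

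### Previous results

Uhlmann, Yang and Zhou [UYZ] proved that $\delta_T=0$ implies isometry for two stationary metrics that are $C^{2n+6}$-close to the Minkowski metric and equal to it outside the cylinder. They also require an orthogonality assumption, a spatial distance assumption, and a bound $\|g-\tilde g\|_{H^2}\le K\|g-\tilde g\|_{H^1}$.

The strongest later results for stationary metrics are due to Stefanov [St], for null geodesics, and Muñoz-Thon [MT], for timelike geodesics. Under simplicity assumptions they prove scattering rigidity for two-dimensional $M$, in a conformal class, for analytic metrics, and locally near generic metrics. They reduce the problem to a magnetic system on $M$, so **both** metrics must be stationary. The conformal rigidity theorem of Paternain and Woolgar [PW] likewise assumes stationarity or an energy condition.

Without stationarity, there are rigidity theorems for real-analytic metrics [LOY, YZ]. Andersson, Dahl and Howard [ADH] treat Lorentzian surfaces, and higher dimensions under an extra volume hypothesis. Oksanen, Rakesh and Salo [ORS] determine smooth time-dependent metrics near the Minkowski metric, but from Cauchy data of the wave equation. Their proof uses wave amplitudes as well as travel times.

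### New results

**Theorem 1 (rigidity).** *Let $T>\operatorname{diam}(M,h)$. There are $N$ and $\varepsilon_0>0$ with the following property. Let $g$ be a stationary metric and $\tilde g$ an arbitrary metric on $\mathbb R\times M$, with*
$$\|g-g_0\|_{C^N}+\|\tilde g-g_0\|_{C^N}<\varepsilon_0. \tag{1}$$
*If $\delta_T(g,\tilde g)=0$, then $\Psi^*\tilde g=g$ for a diffeomorphism $\Psi$ fixing $\mathbb R\times\partial M$ pointwise. If $\tilde g$ is also stationary, then $\Psi(t,x)=(t+a(x),\psi(x))$.*

**Theorem 2 (stability).** *Let $T>\operatorname{diam}(M,h)$, $\ell\in\mathbb N$ and $0<\alpha<1/2$. There are $N$ and $\varepsilon_0>0$ with the following property. Suppose that $g$ is stationary, that (1) holds, and that $\tilde g-g$ vanishes to infinite order on the boundary. Then some diffeomorphism $\Psi$ fixing the boundary pointwise satisfies*
$$\|\Psi^*\tilde g-g\|_{C^\ell}\le\delta_T(g,\tilde g)^\alpha .$$

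**Theorem 3 (sharpness).** *For the Euclidean ball, $g=g_0$ and $\ell=2$, Theorem 2 fails at $\alpha=1/2$, even if a constant factor is allowed on the right.*

No analyticity, decay in time or curvature condition is imposed on $\tilde g$. To my knowledge, Theorem 1 is new even when $g$ is the Minkowski metric.

Theorem 1 also gives the conclusion $a=0$ of [UYZ] under their orthogonality assumption. That assumption makes the spatial geodesics normal to a fixed exterior hyperplane into spacetime geodesics filling each slice $t=\mathrm{const}$. The isometry $\Psi$ maps this family for one metric to the family for the other, so it preserves $t$.

There are three limitations. The integer $N$ is not computed, whereas [UYZ] has $2n+6$. The metrics must be near a product, which [St, MT] do not require for stationary pairs. The case where both metrics depend on time is not treated.

### Idea of the proof

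Rapid oscillations in time are almost invisible to the linearized problem. At second order they leave a mean effect, like the ponderomotive force of averaging theory. We show that no change of the metric can cancel this effect.

The data force a certain quadratic quantity $q(E)$, a function of the particle energy $E$, to satisfy an ordinary differential equation that is singular on the light cone $E=1$. This equation makes the high Taylor coefficients of $q$ at $E=1$ negligible. On the other hand, the coefficient of order $2n+1$ is, up to small errors, minus a square that controls the invisible part of the perturbation.

The use of normal operators and interpolation follows [SU]. The Fourier transform in time was used for stationary light ray transforms in [FIO].

## 2. Geometric preliminaries

Sections 2–6 prove Theorem 2 by contradiction. If it fails, there is a sequence of pairs $(g,\tilde g)$ as in the theorem, converging to $(g_0,g_0)$ in every $C^k$, such that $\delta=\delta_T(g,\tilde g)$ satisfies
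$$\delta^\alpha<\|\Psi^*\tilde g-g\|_{C^\ell}\quad\text{for all }\Psi\text{ fixing the boundary}. \tag{2}$$
In particular $\delta\to0$.

We suppress the index of the sequence. The symbols $\lesssim$, $O$ and $o$ refer to it, and each estimate is asserted for all sufficiently late terms. Convergence or boundedness "in $C^\infty$" means in each $C^k$, uniformly in $t$.

We often use the interpolation inequality $\|v\|_{C^k}\lesssim\|v\|_{C^0}^{1-k/k'}\|v\|_{C^{k'}}^{k/k'}$ and its Sobolev analogue. Both hold on domains with a uniform cone property. Thus a sequence that is bounded in $C^\infty$ and is $O(a)$ in $C^0$ is $O(a^{1-\varepsilon})$ in every $C^k$, for every $\varepsilon>0$.

Identify $M$ with a ball in $\mathbb R^n$ and extend $h$. Put $M_s=\{x:\operatorname{dist}_h(x,M)\le sd\}$ for $0\le s\le4$. Choose $d>0$ so small that every $M_s$ is simple and $M_1$ is s-injective. Extend $g-g_0$ by a Seeley extension operator in $x$, and put $\tilde g=g$ outside $\mathbb R\times M$. Then $g$ is still stationary, and $g,\tilde g\to g_0$ in $C^\infty$.

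Fix $c\in(0,1/10)$ with $(1+4c)\operatorname{diam}M<T$, and put $T_1=T+2\operatorname{diam}M_4+2$. Call a geodesic *fast* if $|\dot t/|\dot x|_h-1|<3c$ along it. This ratio is constant along $g_0$-geodesics. The following facts hold for all metrics sufficiently close to $g_0$.

**(G1)** A fast geodesic segment over $M_4$ has bounded duration, and it meets each $\mathbb R\times M_s$ in a connected set. Indeed, strict convexity of $\mathbb R\times\partial M_s$ in fast directions is stable under perturbation.

**(G2)** Each $z\in\mathbb R\times M_3$ has a normal neighbourhood containing $[t_z-T_1,t_z+T_1]\times M_3$. For $w$ in this set, let $\gamma:[0,1]\to\mathbb R^{1+n}$ be the radial geodesic from $z$ to $w$, and put $\sigma(z,w)=-g(\dot\gamma,\dot\gamma)$. The function $\sigma$ is smooth and depends continuously on the metric in $C^\infty$. The initial and final covectors of $\gamma$ are $\frac12d_z\sigma$ and $-\frac12d_w\sigma$.

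**(G3)** If a future causal curve in $\mathbb R\times M_3$ joins these points $z$ and $w$, then $\sigma(z,w)\ge0$ and the curve has length at most $\sqrt{\sigma(z,w)}$ [ON, Propositions 5.34 and 10.46].

Objects associated with $\tilde g$ carry a tilde.

**Lemma 4.** *Let $z,w\in\mathbb R\times(M_3\setminus\operatorname{int}M)$ be joined by a future causal radial $g$-geodesic $\gamma$ with $\dot t/|\dot x|_h\le1+2c$. Then $|\sigma-\tilde\sigma|(z,w)\lesssim\delta$.*

*Proof.* We first show that $\tilde\sigma\ge\sigma-C\delta$. If $\gamma$ misses $\mathbb R\times\operatorname{int}M$, this follows from (G3).

Otherwise let $a$ and $b$ be the first and last points of $\gamma$ in $\mathbb R\times M$, and let $l$ be its length between them. Then $t_b-t_a\le(1+3c)\operatorname{diam}M+o(1)$. Take $\delta'$ slightly larger than $\delta$, and let $b',w'$ be the translates of $b,w$ by time $2\delta'$. Appending a vertical segment gives $\tau_g(a,b')\ge l+\delta'$. Hence $\tau_{\tilde g}(a,b')>l$, and some $\tilde g$-causal curve from $a$ to $b'$ has length greater than $l$.

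Concatenate this curve with the initial part of $\gamma$ and with the translate of the final part. Both parts lie where $\tilde g=g$, and $g$ is stationary. By (G3), $\tilde\sigma(z,w')\ge\sigma(z,w)$. Letting $\delta'\downarrow\delta$ proves the claim.

If $\tilde\sigma>\sigma$, the radial $\tilde g$-geodesic is timelike and fast. The same argument then applies with the two metrics exchanged. ∎

### Phase space

Write covectors as $p=(-E,\xi)$ and put $H=\frac12g^{-1}(p,p)$. Our Poisson bracket is $\{a,b\}=\partial_pa\cdot\partial_zb-\partial_za\cdot\partial_pb$. The geodesic vector field is $X=\{H,\cdot\}$, and its flow is $\Phi_s$. A *tensor* means a quadratic form $f=f^{\mu\nu}(z)p_\mu p_\nu$; its norms are those of its coefficients.

Since $g$ is stationary, $E$ and $r=(2H+E^2)^{1/2}$ are first integrals. For $g_0$ we have $r=|\xi|_h$. On the cone $|E/r-1|<2c$ we use coordinates $(z,\theta,E,r)$, where $\theta=\xi/|\xi|_h$. In these coordinates
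$$dz\,dp=r^{n-1}J(x,\theta,E/r)\,dt\,d\nu\,dE\,dr ,$$
where $d\nu$ is the Liouville measure of the unit cosphere bundle of $h$, and $J\to1$ in $C^\infty$. The flow preserves $J\,dt\,d\nu$ on each level set of $(E,r)$.

Unless stated otherwise, we restrict homogeneous functions to
$$\Sigma=\{r=1,\ 1\le E\le1+c\}.$$
These covectors are future causal, and $E=1$ is the light cone. For a function $v$ of $E$, we write $v_j$ for its $j$-th Taylor coefficient at $E=1$.

## 3. Linear estimates

For $y\in\Sigma$ over $\operatorname{int}M_2$, let $-s_-(y)<0<s_+(y)$ be the parameters at which its geodesic reaches $\mathbb R\times\partial M_2$. Put
$$Rv(y)=\int_{-s_-}^0v(\Phi_sy)\,ds,\qquad Iv(y)=\int_{-s_-}^{s_+}v(\Phi_sy)\,ds .$$
Over compact subsets of $\operatorname{int}M_2$, these operators are uniformly bounded on $C^k$ and $H^k$ for $k\ge0$. If $v$ is supported over $M_1$, then $RXv=v$ and $IXv=0$.

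Fix $\varphi\in C_c^\infty(\operatorname{int}M_2)$ equal to $1$ near $M_1$, and a nonzero $\chi\in C_c^\infty((1,1+c))$ with $\chi\ge0$. Define
$$\Pi v(z)=\int\chi(E)\,p\,v\,d\theta\,dE\in\mathbb R^{1+n}.$$
For tensors $f$ supported over $M_1$, define $\mathcal Af=(A_1f,A_2f)$ by
$$A_1f=\varphi\,\Pi Rf,\qquad A_2f=\varphi\int\chi J\,(p\otimes p)\,If\,d\theta\,dE .$$
The matrix $\int\chi\,p\otimes p\,d\theta\,dE$ is positive definite. Hence $\Pi$ is injective on functions linear in $p$.

For a frequency $\zeta=(\omega,\kappa)$, put $l_\zeta(p)=E\omega+h^{-1}(\kappa,\xi)$.

**Lemma 5.** *Let $a(x,\theta,E)$ be smooth, with support in a fixed compact subset of $S^*(\operatorname{int}M_2)\times(1,1+c)$. The maps $f\mapsto\int aRf\,d\theta\,dE$ and $f\mapsto\int aIf\,d\theta\,dE$ are pseudodifferential operators of order $-1$ on $\mathbb R^{1+n}$ that commute with time translations. Each symbol seminorm is $O(\|a\|_{C^k})$ for some $k$.*

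*The symbol of $\mathcal A$ converges in $S^{-1}$ to that of the operator $\mathcal A^0$ defined by $g_0$. Over a neighbourhood of $M_1$, and for $\zeta\ne0$:*

*(a) the principal symbol of $A_1^0$ is injective on quadratic forms divisible by $l_\zeta$;*

*(b) the principal symbol of $\mathcal A^0$ is injective when $\omega=0$.*

*Proof.* Insert a factor $\varphi$ in front of $f$. The integral defining $Rf$ evaluates $f$ at $\exp_z(-sp^\sharp)$. The variables $(s,\theta,E)$ are polar coordinates on a cone in $T_z\mathbb R^{1+n}$, and $\exp_z$ is a diffeomorphism. So the first operator has the form
$$\int|y|^{-n}\,b\big(x,|y|,y/|y|\big)\,f(z-y)\,dy ,$$
where $b$ is smooth and compactly supported, and depends continuously on $(g,a)$ in $C^\infty$. The same holds for $I$.

A dyadic decomposition in $y\in\mathbb R^{1+n}$ shows that the Fourier transform of this kernel lies in $S^{-1}$, with the stated bounds and convergence. Replacing $b$ by its value at $|y|=0$ gives the principal symbol. For $g_0$, the two principal symbols are
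$$\int\frac{a\,f(p)}{i(l_\zeta(p)-i0)}\,d\theta\,dE\qquad\text{and}\qquad2\pi\int a\,f(p)\,\delta_0(l_\zeta(p))\,d\theta\,dE ,$$
where $\delta_0$ is the Dirac measure.

If $f=l_\zeta V$ with $V$ linear, the symbol of $A_1^0$ sends $f$ to $-i\Pi V$. This proves (a).

Now let $\omega=0$, and suppose the symbol of $A_2^0$ annihilates $f$. Pairing with $\bar f$ shows that $f(-E,\theta)=0$ whenever $\theta\perp\kappa$ and $\chi(E)>0$. Thus $f$ vanishes on an open subset of the hyperplane $l_\zeta=0$, so it is divisible by $l_\zeta$. Hence (b) follows from (a). ∎

Define $\mathcal A(\omega)b=e^{-i\omega t}\mathcal A(e^{i\omega t}b)$ for $t$-independent tensors $b$.

**Lemma 6.** *Fix $s\in\mathbb R$ and $\Lambda>0$. For $|\omega|\le\Lambda$ and $b$ supported in $M_1$,*
$$\|b\|_{H^s(\mathbb R^n)}\lesssim\|\mathcal A(\omega)b\|_{H^{s+1}(\mathbb R^n)}.$$

*Proof.* By Lemma 5 and continuity in $\omega$, it suffices to treat $\mathcal A^0(\omega)$ for a single $\omega$. This operator is elliptic near $M_1$, by Lemma 5(b). By elliptic regularity and the usual compactness argument, it remains to show that a smooth $b$ in its kernel, supported in $M_1$, is zero.

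Pair $A_2^0(\omega)b$ with $\bar b$ and use Santaló's formula. This gives
$$\int e^{i\omega Es}\,b\big(x(s);-E,\theta(s)\big)\,ds=0 \tag{3}$$
for every maximal unit speed $h$-geodesic and every $E$ in an interval. By analyticity, (3) holds for all $E$.

Write $b=b^{(2)}(\xi)+Eb^{(1)}(\xi)+E^2b^{(0)}$, and let $X_h$ be the geodesic vector field of $h$.

If $\omega=0$, the three terms have zero ray transforms separately. By s-injectivity, $b=X_hV$ on $M_1$, where $V$ is linear in $p$ and vanishes on $\partial M_1$.

If $\omega\ne0$, put
$$V^{(0)}=\frac{b^{(0)}}{i\omega},\qquad V^{(1)}=\frac{b^{(1)}-X_hV^{(0)}}{i\omega},\qquad V=V^{(1)}+EV^{(0)}.$$
Then $b-(i\omega E+X_h)V$ is independent of $E$ and satisfies (3). It vanishes by Fourier inversion along each geodesic.

In both cases $R(e^{i\omega t}b)=e^{i\omega t}V$ over $M_1$. The equation $A_1^0(\omega)b=0$ gives $\Pi V=0$. Hence $V=0$ and $b=0$. ∎

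**Lemma 7.** *Let $Q=(Q_{\mu\nu}(x))$ be smooth on $M_2$. Suppose $\int Q\cdot XV\,dx=0$ for all $t$-independent $V$ that are linear in $p$ and compactly supported in $\operatorname{int}M_1$. For each $k\geq 1$ there is a $t$-independent function $W$ on $\Sigma$ over $M_1$, supported in $E\in\operatorname{supp}\chi$, such that*
$$XW=0,\qquad\|W\|_{C^k}\lesssim\|Q\|_{C^{k'}},\qquad\int Q\cdot b\,dx=\int Wb\,J\,d\nu\,dE$$
*for all smooth $t$-independent tensors $b$ supported in $M_1$. Here $k'$ depends only on $k$ and $n$.*

*Proof.* Apply Lemma 6 in $H^{-s}$ with $s$ large, and then the Hahn–Banach theorem. We obtain $a_1,a_2\in H^{s-1}$, of norm $O(\|\varphi Q\|_{H^s})$, with
$$\int Q\cdot b\,dx=(A_1(0)b,a_1)+(A_2(0)b,a_2).$$
Taking $b=XV$ gives $(\Pi V,a_1)=0$ for all admissible $V$, so $a_1=0$ on $M_1$.

The right side therefore equals $\int(w_1Rb+w_2Ib)J\,d\nu\,dE$, where $w_1$ vanishes over $M_1$. Take $W=(I-R)w_1+Iw_2$. The integral identity follows from invariance of the measure. Over $M_1$ we have $XW=-w_1=0$. Sobolev embedding gives the bound. ∎

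## 4. A normal form to second order

### Choice of gauge

For $y\in\Sigma$ over $z\in\mathbb R\times M_1$, let $z_-(y)\in\mathbb R\times\partial M_2$ be the base point of $\Phi_{-s_-}y$. For $w$ near $z$, put
$$G(z,w)=\int\chi(E)\,p\;\frac{\tilde\sigma(z_-(y),w)-\sigma(z_-(y),z)}{2s_-(y)}\,d\theta\,dE .$$
The function $G$ is bounded in $C^\infty$, and $G(z,z)\to0$. By (G2),
$$\partial_wG(z,z)=-\int\chi\,p\otimes p\,d\theta\,dE+o(1).$$
The implicit function theorem gives a map $F$ with $G(z,F(z))=0$, such that $F-\mathrm{id}\to0$ in $C^\infty$ and $|F(z)-z|\lesssim|G(z,z)|$.

By Lemma 4 and interpolation, $F-\mathrm{id}=O(\delta^{1-\varepsilon})$ in every $C^k$ over $M_1\setminus\operatorname{int}M$. Extend this restriction to a map $U$ on $\mathbb R\times M_1$ with the same bounds. Then $\Psi=F-U$, extended by the identity, is a diffeomorphism. It is the identity outside $\mathbb R\times\operatorname{int}M$ and tends to the identity in $C^\infty$.

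**Replace $\tilde g$ by $\Psi^*\tilde g$.** This preserves $\delta$ and all our hypotheses. The new function $G$ satisfies
$$|G(z,z)|\lesssim\delta^{1-\varepsilon}\quad\text{on }\mathbb R\times M_1,\text{ for every }\varepsilon>0. \tag{4}$$

Put $m=\tilde H-H$ and $D=\|m\|_{C^0}$. The tensor $m$ is supported over $M$, and $D\to0$. By (2), $D>0$. We write
$$a\preceq b\quad\text{if}\quad a\lesssim D^{-\varepsilon}b\ \text{ for every }\varepsilon>0 .$$
Interpolation gives $\|m\|_{C^k}\preceq D$. So (2) gives $\delta^\alpha\preceq D$. Fix $\eta\in(0,1/4)$ with $2+3\eta<1/\alpha$. For all small $\varepsilon$ we then have
$$\delta^{1-\varepsilon}\lesssim D^{2+3\eta}. \tag{5}$$
This is the only use of $\alpha<1/2$.

**Proposition 8.** *Let $\mu(t)=\|m\|_{C^1([t-3T_1,t+3T_1]\times M)}$. There is a function $S$ on the cone over $\Sigma$, homogeneous of degree one and supported over a fixed compact subset of $\operatorname{int}M_1$, such that on $\Sigma$, for every $k$,*
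$$\|S\|_{C^k}\preceq D,\qquad XS=m+\tfrac12\{S,m\}+e,\qquad\|e\|_{C^k}\preceq D^{2+3\eta}, \tag{6}$$
$$|XS-m|+|\Pi S|\lesssim\mu(t)^2+D^{2+3\eta}. \tag{7}$$

*Proof.* **Step 1: a conjugacy.** On the cone $|E/r-1|<2c$ over $\operatorname{int}M_2$, define $K=\tilde\Phi_s\circ\Phi_{-s}$ with $s=s_-(y)$. The two flows agree near $\partial M_2$, so this expression is locally independent of $s$. Thus $K$ is symplectic and homogeneous, and hence preserves $p\cdot dz$. Also $\tilde H\circ K=H$.

Near the part of $\Sigma$ over $M_1$, Gronwall's inequality bounds $|K(y)-y|$ by a constant times the $C^1$ norm of $m$ within time $T_1$ of $y$. By interpolation, $\|K-\mathrm{id}\|_{C^k}\preceq D$ there.

We claim that
$$|K(y)-y|\lesssim D^{2+3\eta}\quad\text{for }y\in\Sigma\text{ over }M_1\setminus M_{1/2}. \tag{8}$$
Let $w$ be the base point of $y$ and let $z=z_-(y)$. We have $\sigma(z,w)\ge0$, and $\partial\sigma/\partial t_w$ has a uniform positive lower bound near $(z,w)$. So Lemma 4 applies on a truncated cone of fixed size in $\mathbb R^{2+2n}$ with vertex $(z,w)$. Interpolation on this cone gives $|d(\sigma-\tilde\sigma)(z,w)|\lesssim\delta^{1-\varepsilon}$. By (G2), $\Phi_1(z,\frac12d_z\sigma)=(w,-\frac12d_w\sigma)$, and likewise for $\tilde g$. Lipschitz continuity of $\tilde\Phi_1$, homogeneity and (5) now give (8).

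**Step 2: a generating function.** We use Poincaré's midpoint construction. Write $K(z,p)=(z',p')$ and $(\bar z,\bar p)=\frac12(z+z',p+p')$. The midpoint map is $C^1$-close to the identity, so we can define
$$S(\bar z,\bar p)=\bar p\cdot(z'-z).$$
From $p'\cdot dz'=p\cdot dz$ we get
$$dS=(z'-z)\cdot d\bar p-(p'-p)\cdot d\bar z .$$
Thus $K(y)-y$ equals the Hamiltonian vector $\Xi$ of $S$ at the midpoint $\bar y$. The identity $\tilde H\circ K=H$ reads
$$(H+m)(\bar y+\Xi/2)=H(\bar y-\Xi/2).$$
Expand both sides at $\bar y$. The second derivatives of $H$ cancel, and $\Xi H=-XS$. Hence
$$XS=m+\tfrac12\{S,m\}+O\big(|\Xi|^3+\|m\|_{C^2}|\Xi|^2\big).$$

Let $\bar y\in\Sigma$ lie over $M_1\setminus M_{1/2}$. By (8), the midpoint map moves $\bar y$ by $O(D^{2+3\eta})$. Its inverse is uniformly Lipschitz, so it also moves $\bar y$ by $O(D^{2+3\eta})$. Hence $S(\bar y)=O(D^{2+3\eta})$.

Multiply $S$ by a fixed cutoff in $x$ that equals $1$ near $M_{1/2}$ and is supported in $\operatorname{int}M_1$. Interpolation gives (6). The Gronwall bound on $\Xi$ gives the estimate for $XS-m$ in (7), even with the time window $T_1+1$ in place of $3T_1$.

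**Step 3: the gauge condition.** Let $\sigma_\lambda$ correspond to the Hamiltonian $H+\lambda m$, for $0\le\lambda\le1$. The first variation formula gives $\partial_\lambda\sigma_\lambda=2\int_0^1m$, integrated along the lifted radial geodesic. This geodesic is within $O(\mu)$ of the one for $\lambda=0$. Therefore
$$\frac{(\tilde\sigma-\sigma)(z_-(y),z)}{2s_-(y)}=Rm(y)+O(\mu^2),$$
where $z$ is the base point of $y$. By (4) and (5), $\Pi Rm=O(\mu^2+D^{2+3\eta})$ over $M_1$. Since $S=Rm+R(XS-m)$, this proves (7). ∎

## 5. Localization in time

Choose $(t_*,x_*)$ with $|m(t_*,x_*)|\ge D/2$. Put
$$L=D^{-\eta},\qquad\beta(t)=\operatorname{sech}\frac{t-t_*}{L},\qquad f=\beta m,\qquad u=\beta S,\qquad\rho=Xu-f .$$
Then $|\partial_t^j\beta|\lesssim L^{-j}\beta$ and $\int\beta^2dt=2L$. Unmarked norms below are $L^2$ norms.

Since $\|m\|_{C^1}\preceq D$, we have $|m|\ge D/4$ on a ball of radius comparable to $D^\varepsilon$, for every $\varepsilon>0$. Hence $D\preceq\|f\|$. Interpolating between $\|f\|$ and $\|f\|_{H^{k'}}\lesssim L^{1/2}$ gives $\|f\|_{H^k}\preceq\|f\|$.

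Next, $\rho=(X\beta)S+\beta(XS-m)$ and $\Pi u=\beta\,\Pi S$. By Proposition 8 and interpolation, their $H^k$ norms are $\preceq L^{-1/2}D+L^{1/2}D^2$. Finally, $u=Rf+R\rho$ and $If=-I\rho$. We conclude that, for every $k$,
$$\|f\|_{H^k}+\|u\|_{H^k}\preceq\|f\|,\qquad\|\rho\|_{H^k}+\|\mathcal Af\|_{H^k}\preceq D^{\eta/2}\|f\|. \tag{9}$$
In particular $\|\rho\|_{H^k}\big(\|f\|_{H^k}+\|u\|_{H^k}\big)=o(\|f\|^2)$.

By Lemma 6 and Plancherel's theorem in $t$, the part of $f$ with $|\omega|\le\Lambda$ has norm $o(\|f\|)$, for each fixed $\Lambda$. The remaining part has $H^{-1}$ norm at most $\|f\|/\Lambda$. Thus
$$\|f\|_{H^{-1}}=o(\|f\|). \tag{10}$$

**Lemma 9.** *Put $S^{(0)}=\int\beta^2S\,dt$ and $b=\int\beta^2m\,dt$. Then*
$$XS^{(0)}=b+\tfrac12\int\{u,f\}\,dt+o(\|f\|^2)\quad\text{in every }C^k. \tag{11}$$

*Proof.* Put $S^{(j)}=\int\partial_t^j(\beta^2)S\,dt$. Multiply (6) by $\beta^2$ and integrate in $t$. The error in (11) is
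$$(Xt)S^{(1)}+\int\beta^2e\,dt+\tfrac12\int\big(\beta^2\{S,m\}-\{u,f\}\big)\,dt .$$
The second term is $\preceq D^{2+2\eta}\preceq D^{2\eta}\|f\|^2$. The integrand of the third is $\pm(\beta'/\beta)(u\,\partial_{p_0}f-f\,\partial_{p_0}u)$. So the third term is $\preceq L^{-1}\|f\|^2$, by (9) and Sobolev embedding.

It remains to prove that
$$\|S^{(j)}\|_{C^k}\preceq L^{-1}\|f\|^2\qquad\text{for all }j\ge1\text{ and all }k. \tag{12}$$
This holds for large $j$, because $S^{(j)}=O(L^{1-j})$. We use downward induction on $j$. We have
$$XS^{(j)}=b^{[j]}+(Xt)S^{(j+1)}+e^{[j]},$$
where $b^{[j]}=\int\partial_t^j(\beta^2)m\,dt$ is a tensor and $e^{[j]}=\int\partial_t^j(\beta^2)(XS-m)\,dt$.

Sobolev embedding on time slabs and (9) give $\int\beta^2\mu^2dt\preceq\|f\|^2$. So (7) and interpolation give, for $j\ge1$,
$$\|e^{[j]}\|_{C^k}+\|\Pi S^{(j)}\|_{C^k}\preceq L^{-1}\|f\|^2 .$$
By the induction hypothesis, $v=(Xt)S^{(j+1)}+e^{[j]}$ satisfies the same bound.

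Now $Rb^{[j]}=S^{(j)}-Rv$ and $Ib^{[j]}=-Iv$. So $\mathcal A(0)b^{[j]}$ satisfies this bound in every Sobolev norm. By Lemma 6, so does $b^{[j]}$. Since $S^{(j)}=R(b^{[j]}+v)$, (12) follows. ∎

## 6. The second variation at the light cone

For a function $v$ on $\Sigma$, write $[v](E)=\int v\,J\,dt\,d\nu$. Put
$$P(E)=[\beta^2m]=\int b\,J\,d\nu,\qquad q(E)=[Xu\cdot\partial_tu].$$
Recall that subscripts denote Taylor coefficients at $E=1$.

**Lemma 10.** *For each $k\ge3$, $P_k=o(\|f\|^2)$.*

*Proof.* As a functional of the tensor $b$, the coefficient $P_k$ has the form $\int Q\cdot b\,dx$ with $Q$ smooth. For $g_0$, the function $P$ is a quadratic polynomial in $E$, so $Q\to0$ in $C^\infty$. By invariance of $J\,d\nu$, the tensor $Q$ satisfies the hypothesis of Lemma 7.

That lemma gives a first integral $W$ with $W\to0$ in a $C^j$ norm of any prescribed order. Multiplying (11) by $WJ$ and integrating, we get
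$$P_k=-\tfrac12\int W\{u,f\}\,J\,dt\,d\nu\,dE+o(\|f\|^2).$$
Each term of $\{u,f\}$ contains one $z$-derivative and one $p$-derivative. Derivatives in $r$ are removed by homogeneity. After integration by parts, the integral is a finite sum of terms
$$\int f^{\mu\nu}(z)\,\partial_z^{\gamma}\Big(\int a\,u\,d\theta\,dE\Big)dz,\qquad|\gamma|\le1 .$$
Here $a$ is independent of $t$, is compactly supported as in Lemma 5, and tends to $0$ in $C^{j-1}$.

Insert $u=Rf+R\rho$ and take $j$ large. By Lemma 5, the inner integral has $H^1$ norm $o(1)(\|f\|+\|\rho\|_{H^1})$. The claim follows from (9). ∎

**Lemma 11.** *For each $k\ge n+2$, $q_k=o(\|f\|^2)$.*

*Proof.* Extend the bracket to all $r$ by $[v](E,r)=\int v\,r^{n-1}J\,dt\,d\nu$. The Hamiltonian field $Z=\{u,\cdot\}$ preserves $dz\,dp$. Testing against functions of $(E,r)$ therefore gives
$$[Zf]=\partial_E[f\,ZE]+\partial_r[f\,Zr].$$
Here $ZE=\partial_tu$. Since $r^2=2H+E^2$, we also have $Zr=(E\partial_tu-Xu)/r$.

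The function $[f\,Zr]$ is homogeneous of degree $n+2$ in $(E,r)$. So at $r=1$, the derivative $\partial_r$ acts on it as $n+2-E\partial_E$. With $\hat q=[f\partial_tu]$, we obtain the exact identity
$$[\{u,f\}]=(1-E^2)\hat q'+(n+1)E\hat q-(n+2-E\partial_E)[fXu].$$

Integrating (11) against $J\,d\nu$ gives $[\{u,f\}]=-2P+o(\|f\|^2)$. By (9), we may replace $\hat q$ by $q$ and $[fXu]$ by $[f^2]$. Therefore
$$(E^2-1)q'-(n+1)Eq=2P-(n+2-E\partial_E)[f^2]+o(\|f\|^2) \tag{13}$$
in every $C^k([1,1+c])$.

Up to $o(\|f\|^2)$, the function $[f^2]$ equals $\int f(z;-E,\theta)^2dt\,d\nu$. This is a polynomial in $E$ of degree at most $4$. Its image under $n+2-E\partial_E$ has degree at most $n+1$; when $n=2$, this is because the operator annihilates $E^4$.

Take the coefficient of $(E-1)^k$ in (13) and use Lemma 10. This gives
$$(2k-n-1)\,q_k+(k-n-2)\,q_{k-1}=o(\|f\|^2)\qquad(k\ge n+2).$$
At $k=n+2$ the second term vanishes. The lemma follows by induction on $k$. ∎

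The coefficients $u_j$ are functions on $\mathbb R\times S^*M_1$. We next show that their time derivative controls all their first derivatives.

**Lemma 12.** *For each $j$, $\|u_j\|_{H^1}\lesssim\|\partial_tu_j\|+\|f\|$.*

*Proof.* By Lemma 5(b), $\mathcal A$ is uniformly elliptic over $M_1$ in a cone $|\kappa|\ge C_0|\omega|$. Use a Fourier multiplier of order zero to split $f=f'+f''$, so that $|\kappa|\le3C_0\langle\omega\rangle$ on the spectrum of $f'$, and $|\kappa|\ge2C_0\langle\omega\rangle$ on that of $f''$. The microlocal elliptic estimate and (9) give, for every $k$,
$$\|f''\|_{H^k}\lesssim\|\mathcal Af\|_{H^{k+1}}+\|f\|\lesssim\|f\| .$$
We have $u=R(\varphi f')+R(\varphi f'')+R\rho$. By the trace theorem, $u_j$ differs from $v=(R(\varphi f'))_j$ by $O(\|f\|)$ in $H^1$.

Localize with a partition of unity to a coordinate patch $y$ of $S^*(\operatorname{int}M_2)$, with dual variable $\upsilon$. Since $g$ is stationary, the localized $v$ is a finite sum of terms
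$$\int a(y,s)\,(\partial^\gamma f')\big(t+t(y,s),\,x(y,s)\big)\,ds,\qquad|\gamma|\le j .$$
The amplitudes $a$ have fixed compact support, and $a$, $t(y,s)$ and $x(y,s)$ are bounded in $C^\infty$. Hence
$$\hat v(\omega,\upsilon)=\int\mathcal K(\omega,\upsilon,\kappa)\,\widehat{f'}(\omega,\kappa)\,d\kappa ,$$
where $\mathcal K$ is an oscillatory integral in $(y,s)$. Its phase is $\omega\,t(y,s)+\kappa\cdot x(y,s)-\upsilon\cdot y$, and its amplitude is $O(\langle\omega\rangle^j)$.

Let $\mathcal Z=\{|\upsilon|\ge C_1\langle\omega\rangle\}\cup\{|\omega|\le1\}$ with $C_1$ large. Since $|\kappa|\le3C_0\langle\omega\rangle$, integration by parts in $y$ gives $\mathcal K=O(\langle(\omega,\upsilon)\rangle^{-k})$ on $\mathcal Z$, for every $k$.

By Cauchy–Schwarz in $\kappa$, the part of $v$ with frequencies in $\mathcal Z$ is $O(\|f\|)$ in $H^1$. The same is then true of $u_j$. Outside $\mathcal Z$ we have $\langle(\omega,\upsilon)\rangle\lesssim|\omega|$, so the rest of $u_j$ has $H^1$ norm $O(\|\partial_tu_j\|)$. ∎

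### End of the proof of Theorem 2

Put
$$\mathcal N=\|f\|+\sum_{j\le n}\|u_j\|_{H^1}.$$
Let $f^0_j$ be the Taylor coefficients at $E=1$ of the quadratic polynomial $E\mapsto f(z;-E,\theta)$. Thus $f^0_j=0$ for $j\ge3$.

The vector field $B(E)=JX$ on $\mathbb R\times S^*M_1$ commutes with $\partial_t$ and is divergence free for $dt\,d\nu$. It converges to $E\partial_t+X_h$ in $C^\infty$. With $Y=\partial_t+X_h$, this means
$$B_0\to Y,\qquad B_1\to\partial_t,\qquad B_j\to0\quad(j\ge2).$$
Put $w=Bu=J(f+\rho)$. By (9), $\|w_j-f_j^0\|=o(\|f\|)$ for each $j$. Comparing Taylor coefficients, with $u_{-1}=0$, gives
$$Yu_j+\partial_tu_{j-1}=f_j^0+\mathcal E_j,\qquad\|\mathcal E_j\|=o(\mathcal N),\qquad0\le j\le n. \tag{14}$$
In particular $\|\partial_tu_{j-1}\|\lesssim\|u_j\|_{H^1}+\|f\|+o(\mathcal N)$. Lemma 12 and downward induction on $j$ give
$$\mathcal N\lesssim\|\partial_tu_n\|+\|f\|. \tag{15}$$

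**Step 1: positivity.** The following computation is a form of Wigner's $2n+1$ rule in perturbation theory. The bilinear forms $\mathcal B_k(v,v')=\int B_kv\,\partial_tv'\,dt\,d\nu$ are symmetric, because $B_k$ and $\partial_t$ are commuting skew operators. We have
$$q_{2n+1}=\sum_{i+j+k=2n+1}\mathcal B_k(u_i,u_j).$$
For fixed $j$, the sum over $i$ and $k$ equals $d_j=\int w_{2n+1-j}\,\partial_tu_j$. So $q_{2n+1}=\sum_jd_j$. The indices $i$ and $j$ cannot both exceed $n$, so symmetry also gives
$$q_{2n+1}=2\sum_{j>n}d_j+\sum_{i,j\le n}\mathcal B_{2n+1-i-j}(u_i,u_j).$$
Eliminating $\sum_{j>n}d_j$ between these two formulas,
$$q_{2n+1}=2\sum_{j\le n}d_j-\sum_{i,j\le n}\mathcal B_{2n+1-i-j}(u_i,u_j).$$
For $j\le n$ we have $2n+1-j\ge3$, so $d_j=o(\mathcal N^2)$. In the last sum the index of $\mathcal B$ is at least $2$, except when $i=j=n$. Hence
$$q_{2n+1}=-\|\partial_tu_n\|^2+o(\mathcal N^2).$$
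By Lemma 11, $\|\partial_tu_n\|=o(\mathcal N)$. Together with (15), this gives
$$\mathcal N\lesssim\|f\|,\qquad\|\partial_tu_n\|=o(\|f\|). \tag{16}$$

**Step 2: ellipticity at all frequencies.** Eliminating $u_0,\dots,u_{n-1}$ from (14) yields
$$Y^{n+1}\partial_tu_n=\partial_t\sum_{j=0}^n(-\partial_t)^{n-j}Y^j\big(f_j^0+\mathcal E_j\big). \tag{17}$$
Define a differential operator of order $n+1$ on tensors by
$$\mathcal Df=\int\theta\otimes\theta\;\partial_t\sum_{j=0}^2(-\partial_t)^{n-j}Y^jf_j^0\,d\theta .$$
By (14), (16), (17) and duality, $\|\mathcal Df\|_{H^{-n-1}}=o(\|f\|)$.

For $\omega\ne0$, Taylor's formula shows that the principal symbol of $\mathcal D$ is
$$f\longmapsto i\omega(-i\omega)^n\int\theta\otimes\theta\;f\big(-E_*(\theta),\theta\big)\,d\theta,\qquad E_*(\theta)=-\frac{h^{-1}(\kappa,\theta)}{\omega}.$$
The function $f(-E_*(\theta),\theta)$ is a quadratic form in $\theta$, so it vanishes if its second moments do. In that case $f$ vanishes on the hyperplane $l_\zeta=0$, and so is divisible by $l_\zeta$.

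By Lemma 5(a), the pair $(\mathcal D,\mathcal A^0)$ therefore has injective principal symbol when $\omega\ne0$. By Lemma 5(b), it also has injective principal symbol when $\omega=0$. The symbols are independent of $t$, so the elliptic estimate holds on the whole cylinder:
$$\|f\|\lesssim\|\mathcal Df\|_{H^{-n-1}}+\|\mathcal A^0f\|_{H^1}+\|f\|_{H^{-1}} .$$
We have just shown that the first term on the right is $o(\|f\|)$. So is the second, by (9) and Lemma 5, and so is the third, by (10). Since $f\ne0$, this is a contradiction. Theorem 2 is proved. ∎

## 7. Proofs of Theorems 1 and 3

*Proof of Theorem 1.* We first determine the boundary jet, following the argument of [LSU].

The two normal exponential maps of the timelike boundary differ by a diffeomorphism of a collar that fixes the boundary and is close to the identity. Cut it off and pull back $\tilde g$. This costs finitely many derivatives in (1). Afterwards the metrics have the forms $ds^2+g_s$ and $ds^2+\tilde g_s$ in the same boundary normal coordinates.

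Suppose that $\tilde g-g$ does not vanish to infinite order on the boundary. Let $j$ be least such that $\Theta=\partial_s^j(\tilde g_s-g_s)|_{s=0}$ is not identically zero. Fast timelike vectors form a nonempty open subset of each tangent space of the boundary. So $\Theta(v,v)\ne0$ for some such vector $v$.

Assume first that $\Theta(v,v)<0$. By strict convexity, there are arbitrarily short timelike $g$-geodesics $\gamma$ with endpoints on the boundary, interior in $\{s>0\}$, and velocity close to $v$. On the interior of such a geodesic,
$$(\tilde g-g)(\dot\gamma,\dot\gamma)=s^j\big(\Theta(v,v)/j!+o(1)\big)<0 .$$
So $\gamma$ is strictly longer for $\tilde g$ than for $g$. By (G3), it is maximizing for $g$. This contradicts $\delta_T=0$. If $\Theta(v,v)>0$, exchange the two metrics; this step does not use stationarity.

Theorem 2 now applies with $\delta_T=0$ and gives $\Psi$.

Finally, suppose $\tilde g$ is stationary. Conjugating $\Psi$ by a time translation gives another isometry fixing the boundary. The two isometries have the same differential on the boundary, so they coincide. Thus $\Psi$ commutes with time translations, and has the stated form. ∎

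*Proof of Theorem 3.* Given $N$, fix $k>N+3$. Let $\vartheta\in C_c^\infty(\mathbb R\times\operatorname{int}M)$ equal $1$ near the origin. Put
$$a=\lambda^{-k}\vartheta(z)\cos\lambda t,\qquad g^s=(1+sa)g_0,\qquad\tilde g=g^1 .$$
Then $\tilde g\to g_0$ in $C^N$ as $\lambda\to\infty$.

Let $\gamma_s$ be the radial $g^s$-geodesic between two boundary points with $0\le t_w-t_z\le T$. It stays in the cylinder, because the cylinder is convex and geodesics are straight outside $\operatorname{supp}\vartheta$. So $\tau_{g^s}=\sqrt{\max(\sigma_s,0)}$.

The first variation formula gives
$$\partial_s\sigma_s=\sigma_s\int_0^1\frac{a}{1+sa}\circ\gamma_s .$$
Since $|\gamma_s-\gamma_0|\lesssim\|a\|_{C^1}$, it follows that
$$\sigma_1=\sigma_0\exp\Big(\int_0^1a\circ\gamma_0+O(\|a\|_{C^1}^2)\Big).$$
If the segment $\gamma_0$ is causal and meets $\operatorname{supp}\vartheta$, its duration is bounded below. Integration by parts then gives $\int_0^1a\circ\gamma_0=O(\lambda^{-\infty})$. Hence $\delta_T(g_0,\tilde g)\lesssim\lambda^{2-2k}$.

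A bound $\|\Psi^*\tilde g-g_0\|_{C^2}\le C\delta_T^{1/2}$ would make the scalar curvature of $\tilde g$ uniformly $O(\lambda^{1-k})$. But at the origin its absolute value is $(n+o(1))\lambda^{2-k}$. This is a contradiction. ∎

In this example the linearized data are $O(\lambda^{-\infty})$. So the linearized problem has no Hölder stability, and Theorem 2 is a nonlinear effect.
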